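# Nearly optimal minimax estimator for mixtures of arbitrary densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a mixture of $N$ known densities from $n$ samples, in squared Hellinger loss and with no assumption on the components. Maximum likelihood can have constant risk on a family whose minimax risk is $O(1/n)$, and the estimators known to be nearly minimax for every family are not known to run in polynomial time. We present the *capped likelihood estimator*, the solution of one convex program, and prove that its risk is within a factor $O(\log^5(nN))$ of the minimax risk for every family. We also determine the minimax risk, up to the same factor, by Kolmogorov widths of small subfamilies. The analysis carries over to density estimation the width argument that L. Zhang [*Ann. Statist.* **41** (2013) 2149–2175] developed for sparse regression with arbitrary design. The results extend to continuous families of components.

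## 1. Introduction

In mixture density estimation, one observes independent samples from an unknown convex combination of known densities and wants to recover the combined density. The model includes Gaussian and Poisson mixtures, topic models with known topics, and the convex aggregation of previously fitted densities. Its standard estimator is maximum likelihood [14]. Nearly optimal rates for that estimator have been proved family by family, using properties such as the analyticity of the Gaussian kernel.

In this paper the components are arbitrary. We ask whether one polynomial time procedure can nearly attain, for *every* family, the minimax risk of that particular family. To our knowledge this question has been open. We answer it affirmatively.

There are good reasons to drop the assumptions. Components often come from a measuring device or an earlier fit, and then they have no useful analytic form. Their likelihood ratios may be unbounded, in which case maximum likelihood can fail completely. They may also be strongly correlated, in which case bounds that depend only on their number are far too pessimistic.

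### 1.1. Problem setup

Let $f_1,\dots,f_N$ be probability densities with respect to a common measure. For $w$ in the probability simplex, write $q_w=\sum_j w_jf_j$, and let $\mathcal M$ be the set of these mixtures. We observe independent $X_1,\dots,X_n$ with density $p\in\mathcal M$. The loss is
$$h^2(p,q)=\int(\sqrt p-\sqrt q)^2 .$$
The risk of an estimator $\hat p$ and the minimax risk are
$$R_{\hat p}(\mathcal M)=\sup_{p\in\mathcal M}\mathbb E\,h^2(\hat p,p),\qquad R^*(\mathcal M)=\inf_{\hat p}R_{\hat p}(\mathcal M).$$
The infimum is over all estimators, with no restriction on running time. We assume $n,N\ge2$ and write $L=\log(nN)$. The symbols $O,\Omega,\Theta$ hide absolute constants only.

### 1.2. Main contribution

The log-likelihood can be written as a maximum over fractional assignments of observations to components. Our estimator adds a penalty that charges each component for the largest share it takes of any single observation. The resulting objective is still concave.

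**Theorem 1.** *For any densities $f_1,\dots,f_N$ and any $n$, the capped likelihood estimator $\hat p\in\mathcal M$ satisfies*
$$R_{\hat p}(\mathcal M)=O\big(L^5\,R^*(\mathcal M)\big).$$
*It is computed in polynomial time from the $nN$ numbers $f_j(X_i)$.*

The only tuning parameter is a fixed multiple of $L^4$. In particular, the estimator does not need to know the minimax risk, and it evaluates no integrals.

The proof also identifies the rate. In Section 2.3 we define a critical dimension $m^*\ge16$. Roughly, it is the number of components beyond which any subfamily has half of its directions too narrow to detect with $n$ samples.

**Theorem 2.** *For any family, $R^*(\mathcal M)=O(L^5m^*/n)$. If $m^*>16$, then also $R^*(\mathcal M)=\Omega(m^*/n)$.*

The family need not be finite.

**Theorem 3.** *Let $\mathcal M$ consist of all mixtures of a measurable family $\{f_\theta\}$. Suppose every $f_\theta$ is within Hellinger distance $n^{-3/2}$ of one of $N$ given members. Then the capped likelihood estimator built on these members has risk $O(L^5R^*(\mathcal M))$ over $\mathcal M$.*

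### 1.3. Intuition

Our starting point is a dichotomy of L. Zhang [31] for regression over the convex hull of the columns of an arbitrary matrix. Either the columns become short after a few directions are projected out, or a few of the columns already span a large Euclidean ball. The first alternative gives an estimator, and the second gives a matching lower bound.

A mixture model has no single Euclidean geometry. Hellinger distance is locally Euclidean, but the inner product depends on the mixture and can vary without bound. We therefore apply the dichotomy to each small subfamily in its own inner product. If some subfamily of $m$ components is wide in half of its directions, then the minimax risk is $\Omega(m/n)$. Otherwise every such subfamily has narrow directions, along which the weights can move at almost no cost. Moving until weights vanish thins any mixture to a sparse one, and sparse mixtures cannot overfit.

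To analyze an estimator in this way, the thinning must also preserve the likelihood of the sample. This fails when many light components each explain their own observation through a spike of negligible mass. The penalty charges for exactly this behavior. We show that every solution can be thinned to a size governed by its penalty, and that the penalty pays for the likelihood lost along the way.

### 1.4. Related work

Metric entropy determines minimax rates for density estimation under general conditions [5, 17, 28]; see [23] for convex classes and [3] for $\rho$-estimators. The general rate-optimal constructions search over nets or compare pairs of candidates. They do not yield a polynomial time algorithm for an arbitrary mixture family.

For maximum likelihood, van de Geer [26] obtained rates for mixtures under entropy and envelope conditions. Nearly minimax rates are known for Gaussian location mixtures [11, 15, 22, 30]. For arbitrary finite families, the closest results are those on convex aggregation. Li and Barron [18] analyze a greedy algorithm, and Dalalyan and Sebbar [9] analyze maximum likelihood, both under conditions on the likelihood ratios. Compton et al. [8] treat unrestricted components. The optimality statements in this line of work concern the worst family of a given size or type. Theorem 1 compares with the minimax risk of the given family, which can be smaller by a power of $n$.

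Polynomial time guarantees of this kind are known in Gaussian regression, for symmetric convex hulls of given columns [31] and for symmetric norm balls [20]. They are also known for the private release of linear queries [21]. The upper bounds in [21, 31] work in one fixed Euclidean space, whereas our problem has none.

Several ingredients are borrowed.

- The variational form of the likelihood is that of Neal and Hinton [19].
- The penalty comes from the facility location relaxation [2] and has been used in exemplar clustering [10, 29].
- Rounding along directions of small norm goes back to Beck and Fiala [4]; the use of small eigenvalues for this purpose appears in [16].
- Splitting and repeated halving follow Talagrand [25] and Chazelle and Matoušek [7].
- Lemma 11(ii) is a standard likelihood ratio inequality, as in [27]. Passing to a midpoint is a standard device for convex models, as in [26].

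## 2. Preliminaries

### 2.1. Basic notation and definitions

We write $|\cdot|$ for the Euclidean norm, $a_{ij}=f_j(X_i)$, and $\ell(q)=\sum_i\log q(X_i)$. The components of $q_w$ are those with $w_j>0$. Ratios $0/0$ are read as $0$.

We use the standard inequalities
$$h^2(p,q)\le\int|p-q|,\qquad h^2(p,q)\le \mathrm{KL}(p\|q)\le\int\frac{(p-q)^2}{q}.$$
The total variation distance between the $n$-fold products of $p$ and $q$ is at most $\sqrt n\,h(p,q)$. For independent $Y_i\in[0,1]$, the bound $\mathbb Ee^{Y_i}\le e^{2\mathbb EY_i}$ gives
$$\Pr\Big[\sum_i Y_i\ge 2\sum_i\mathbb EY_i+x\Big]\le e^{-x}.\tag{1}$$

### 2.2. Minimax risk

The following bound lets us absorb additive terms of order $1/n$.

**Lemma 4.** *A convex model of Hellinger diameter $\rho$ has $R^*=\Omega(\min(\rho^2,1/n))$.*

*Proof.* By convexity and continuity, the model contains two densities at distance $\frac12\min(\rho,n^{-1/2})$. Their $n$-fold products have total variation distance at most $1/2$. Apply Le Cam's two-point inequality. ∎

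### 2.3. Kolmogorov widths

Take a list of $m$ components $f_{j(1)},\dots,f_{j(m)}$, with repetitions allowed, and positive coefficients $t_1,\dots,t_m$. Put
$$g=\sum_c t_cf_{j(c)},\qquad \|\xi\|_g^2=\int\frac{\big(\sum_c\xi_ct_cf_{j(c)}\big)^2}{g}\quad(\xi\in\mathbb R^m).$$
Let $\sigma_1^2\ge\dots\ge\sigma_m^2$ be the eigenvalues of this quadratic form. Then $\sigma_{k+1}$ is the Kolmogorov $k$-width of the ellipsoid $\{\sum_c\xi_ct_cf_{j(c)}:|\xi|\le1\}$ in the norm $(\int u^2/g)^{1/2}$.

Let $d_m$ be the supremum of $\sigma_{\lfloor m/2\rfloor+1}$ over all such lists with $\sum_ct_c=1$. The form has trace at most $1$, so $d_m^2\le2/m$. Define
$$m^*=\min\{m\ge16:\ d_m^2\le1/n\}.$$

The form scales linearly with the coefficients. Hence, for every list of $m^*$ components with positive coefficients, there is a subspace of dimension at least $8$ on which
$$\|\xi\|_g^2\le\frac{\sum_ct_c}{n}\,|\xi|^2.\tag{2}$$
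This is the only property of the family that the upper bound uses.

### 2.4. Maximum likelihood estimator

The maximum likelihood estimator maximizes $\ell$ over $\mathcal M$. That spikes can mislead it is classical [1, 14]. The next lemma, proved in Section 6.1, records the failure for a family of polynomial size.

**Lemma 5.** *For every $n\ge2$ there is a family with $N=n^2+2$ and $R^*\le6/n$ on which maximum likelihood has risk at least $1/2$.*

## 3. Capped likelihood estimator

Call $(w,\pi)$ a *pair* if $w$ is a probability vector and $\pi$ is a nonnegative $n\times N$ matrix whose rows sum to $1$. Define
$$\Phi(w,\pi)=\sum_{i,j}\pi_{ij}\log\frac{w_ja_{ij}}{\pi_{ij}}-\lambda\sum_j\max_i\pi_{ij},\qquad \lambda=C_0L^4,$$
where $C_0$ is a sufficiently large absolute constant. Terms with $\pi_{ij}=0$ vanish. We set $\Phi=-\infty$ if $\pi_{ij}>0=w_ja_{ij}$ for some $i,j$. By joint convexity of relative entropy, $\Phi$ is concave.

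The *capped likelihood estimator* is $q_{\hat w}$, where $(\hat w,\hat\pi)$ maximizes $\Phi$ to within an additive error of $1$.

For the *posterior assignment* $\pi_{ij}=w_ja_{ij}/q_w(X_i)$, the first sum in $\Phi$ equals $\ell(q_w)$. The penalty is at most $\lambda$ times the number of components, and it can be much smaller.

Our upper bound applies to every pair at once.

**Proposition 6.** *Let $n\ge3$ and $p\in\mathcal M$. With probability $1-O(1/n)$, both of the following hold.*

1. *$\max\Phi\ge\ell(p)-O(L^5m^*)$.*
2. *Every pair satisfies $n\,h^2(q_w,p)=O\big((\ell(p)-\Phi(w,\pi))_++L^5m^*\big)$.*

The proof is in Section 6.2. Since $h^2\le2$, and the case $n=2$ is trivial, we obtain the following.

**Corollary 7.** *The capped likelihood estimator has risk $O(L^5m^*/n)$.*

The matching lower bound is proved in Section 6.3.

**Theorem 8.** *If $m\ge16$ and $d_m^2>1/n$, then $R^*(\mathcal M)=\Omega(m/n)$.*

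Theorems 1 and 2 follow from these two results; see Section 6.4.

**Remark 1.** If the components have disjoint supports, then $d_m^2\ge1/m$ for $m\le N$, and $d_m=0$ for $m\ge2N$. Thus $m^*=\Theta(\min(N,n))$, which gives the familiar multinomial rate.

**Remark 2.** Suppose $f_j\le\beta f_l$ for all $j,l$. Every posterior assignment then has $\pi_{ij}\le\beta w_j$, so the maximum likelihood solution has $\Phi\ge\ell(p)-\lambda\beta$. By Proposition 6 and Theorem 2, its risk is $O(L^5(R^*+\beta/n))$. Thus ordinary maximum likelihood is nearly minimax on every family with $\beta=O(nR^*)$, however correlated the components are.

**Remark 3.** We have not optimized the exponent $5$, and we do not know whether a constant factor can be achieved in polynomial time. We also do not claim that $m^*$ can be computed efficiently. The estimator never uses it.

## 4. Algorithms

For fixed $\pi$, the best weights are the column means $w_j=\frac1n\sum_i\pi_{ij}$. This leaves a single maximization over $\pi$.

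> **Algorithm 1** (Capped likelihood estimator)
>
> **Input:** the matrix $a_{ij}=f_j(X_i)$.
>
> 1. Set $\lambda=C_0\log^4(nN)$.
> 2. Among nonnegative matrices $\pi$ with row sums $1$ that vanish where $a_{ij}=0$, maximize to within $1$ the function
> $$\sum_{i,j}\pi_{ij}\log\frac{a_{ij}\sum_{l}\pi_{lj}}{n\,\pi_{ij}}-\lambda\sum_j\max_i\pi_{ij}.$$
> 3. Set $\hat w_j=\frac1n\sum_i\hat\pi_{ij}$ and output $q_{\hat w}$.

Step 2 maximizes an explicit concave function of at most $nN$ variables over a product of simplices. Its absolute value is bounded by a polynomial in the input length. The ellipsoid method therefore solves it in polynomial time [12]. If a row of $(a_{ij})$ is zero, which has probability zero under the model, we output $f_1$.

**Remark 4.** For Kullback–Leibler loss, output $\tilde p=(1-\frac1n)q_{\hat w}+\frac1{nN}\sum_jf_j$. Then $p\le nN\tilde p$, so $\mathrm{KL}(p\|\tilde p)\le(2+L)h^2(p,\tilde p)$ by [6, Lemma 5]. The resulting risk is $O(L^6(R^*+1/n))$, and $R^*$ is at most the minimax Kullback–Leibler risk.

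## 5. Estimator when the family is not finite

For a continuous family, we run Algorithm 1 on a net. Consider, for instance, Gaussian location–scale mixtures in fixed dimension, with means, covariances and inverse covariances bounded by a fixed power of $n$. The net has polynomial size, so the running time is polynomial and $L=O(\log n)$.

*Proof of Theorem 3.* Let $\mathcal M'\subseteq\mathcal M$ be the mixtures of the $N$ given members. Given $p\in\mathcal M$, replace each of its components by a nearest member. Joint convexity of $h^2$ shows that the resulting $p'\in\mathcal M'$ has $h(p,p')\le n^{-3/2}$. The two laws of the sample are then within $1/n$ in total variation. By Theorem 1,
$$\mathbb E_p\,h^2(\hat p,p)\le2\,\mathbb E_{p'}h^2(\hat p,p')+O(1/n)=O\big(L^5R^*(\mathcal M')+1/n\big).$$
Also $R^*(\mathcal M')\le R^*(\mathcal M)$. If $\mathcal M$ has diameter $\rho\ge n^{-1/2}$, Lemma 4 absorbs the term $1/n$. Otherwise the risk is at most $\rho^2=O(R^*(\mathcal M))$, because $\hat p\in\mathcal M$. ∎

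## 6. Proofs

### 6.1. Proof of Lemma 5 (bad example for maximum likelihood)

Let $k=n^2+1$ and take the sample space $\{*,1,\dots,k\}$. Write $\delta_x$ for the point mass at $x$. Let $f_0$ be uniform on $\{1,\dots,k\}$, and let
$$f_j=(1-\tfrac1n)\delta_*+\tfrac1n\delta_j\qquad(1\le j\le k).$$

A mixture $p$ with $p(*)=s$ is within $L_1$ distance $2/n$ of $p_s=(1-s)f_0+s\delta_*$. If $\hat s$ is the observed frequency of $*$, then $\mathbb Eh^2(p_{\hat s},p_s)\le1/n$. Hence $R^*\le6/n$.

Now let $p=f_0$, and let $\hat q$ maximize the likelihood. The optimality conditions say that $\frac1n\sum_if_j(X_i)/\hat q(X_i)\le1$ for all $j$, with equality when $f_j$ has positive weight. Taking $j=X_i$ gives $\hat q(X_i)\ge n^{-2}>f_0(X_i)$. The inequality for $j=0$ is therefore strict, so $f_0$ has weight zero. It follows that $h^2(\hat q,p)\ge\hat q(*)=1-1/n\ge 1/2$. ∎

### 6.2. Proof of Proposition 6

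Throughout this section, $m=m^*$ and $n\ge3$, so $L\ge\log6$. We begin with two consequences of (2).

**Lemma 9.** *Let $G$ be a finite list of components with coefficients $0<t_c\le1/m$, and let $g=\sum_{c\in G}t_cf_{j(c)}$. Given three linear functionals on $\mathbb R^G$, there is $\xi\in[-1,1]^G$ such that all three vanish at $\xi$, fewer than $m$ coordinates lie in $(-1,1)$, and $\|\xi\|_g^2\le|G|/n$.*

*Proof.* Start from $\xi=0$. While at least $m$ coordinates lie in $(-1,1)$, choose $m$ of them. Their coefficients sum to at most $1$. By (2), there is a nonzero $v$ supported on them, annihilated by the three functionals, with $\|v\|_g^2\le|v|^2/n$. Here we used that enlarging the denominator to $g$ only decreases the norm.

The function $\|\xi\|_g^2-|\xi|^2/n$ is thus concave along $v$. Move $\xi$ along $v$ or $-v$ until another coordinate reaches $\pm1$, choosing a direction in which the function does not increase. When the process stops, $\|\xi\|_g^2\le|\xi|^2/n\le|G|/n$. ∎

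**Lemma 10.** *Every $p\in\mathcal M$ admits a mixture $p^\circ$ with $O(mL)$ components and $h^2(p,p^\circ)=O(mL/n)$.*

*Proof.* Write $p=q_{w^*}$. Among probability vectors supported on the support of $w^*$, let $w$ minimize the continuous function
$$\mathrm{KL}(q_w\|p)+\frac{3m}n\sum_jw_j\log\frac1{w_j}.$$
Comparison with $w^*$ gives $\mathrm{KL}(q_w\|p)\le3mL/n$.

Suppose $m$ of the weights lie in an interval $[\omega,2\omega)$ with $\omega>0$. By (2), there is a nonzero $\xi$ supported on them with $\sum_jw_j\xi_j=0$ and
$$\int\frac{(\sum_j\xi_jw_jf_j)^2}{q_w}\le\frac{2m\omega}n|\xi|^2\le\frac{2m}n\sum_jw_j\xi_j^2 .$$
Along the path $w_j(1+s\xi_j)$, the second derivative of the objective at $s=0$ is the left side minus $\frac{3m}n\sum_jw_j\xi_j^2$. This is negative, contradicting minimality.

So each dyadic interval contains fewer than $m$ weights, and only $O(mL)$ weights are at least $1/(nN)$. Delete the others and renormalize. This changes $q_w$ by at most $2/n$ in $L_1$ and gives $p^\circ$. ∎

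Fix $p$ and $p^\circ$, and let $B=\{i:p^\circ(X_i)<p(X_i)/4\}$. All the randomness of the sample enters through the next lemma, which is proved in the Appendix.

**Lemma 11.** *With probability $1-O(1/n)$, the following hold.*

(i) *$0<\sum_ja_{ij}\le n^2Np(X_i)$ for every $i$.*

(ii) *Every mixture $q$ with $s$ components satisfies $\ell(q)-\ell(p)\le-\frac n2h^2(q,p)+8sL$.*

(iii) *Whenever $u=\sum_j\alpha_jf_j$ and $g=\sum_j\gamma_jf_j$, with $|\alpha_j|\le\gamma_j\le4L$ and with $s$ nonzero $\gamma_j$,*
$$\sum_i\Big(\frac{u}{g+p}\Big)^2(X_i)\le n\int\frac{u^2}g+O(sL).$$

(iv) *$|B|=O(mL)$ and $\sum_i\log\max\{p^\circ(X_i)/p(X_i),\,1/4\}\ge-O(mL)$.*

From now on we assume this event.

**A comparison pair.** For each $i\in B$, choose a component that maximizes $a_{ij}$. Its value at $X_i$ is at least $p(X_i)$. Let $q^\dagger=q_{w^\dagger}$ put mass $1-1/n$ on $p^\circ$ and divide mass $1/n$ equally among these $|B|$ choices. If $B$ is empty, take $q^\dagger=p^\circ$.

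The support $T$ of $w^\dagger$ has size $O(mL)$, and
$$h^2(q^\dagger,p)=O(mL/n),\qquad q^\dagger(X_i)\ge\frac{p(X_i)}{n^2}\ \ \text{for all }i,\qquad q^\dagger(X_i)\ge\frac{p(X_i)}8\ \ \text{for }i\notin B.\tag{3}$$
By (iv),
$$\ell(q^\dagger)-\ell(p)\ge-O(mL)-2-2|B|\log n\ge-O(mL^2).$$
The posterior assignment $\pi^\dagger$ therefore satisfies
$$\Phi(w^\dagger,\pi^\dagger)\ge\ell(q^\dagger)-\lambda|T|\ge\ell(p)-O(\lambda mL).\tag{4}$$
This proves part 1 of the proposition.

For part 2, we first convert the penalty into a system of caps, each of which binds on few observations. Put $D=\lambda/(6L)$.

**Lemma 12.** *Let $(w,\pi)$ be a pair with $\Phi(w,\pi)>-\infty$ and $w\ge w^\dagger/2$. There are positive numbers $z_1,\dots,z_N$ and $\tau_1,\dots,\tau_n$ with the following properties.*

(a) *$z_j\ge mLw_j$ for all $j$.*

(b) *$\sum_j\min(w_ja_{ij}/\tau_i,\,z_j)=1$ for all $i$.*

(c) *For each $j$, at most $D$ indices $i$ have $w_ja_{ij}/\tau_i>z_j$.*

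(d) *$\tau_i\ge p(X_i)/16$ for $i\notin B$.*

*Moreover, with $S=\sum_jz_j$,*
$$\sum_i\log\tau_i-DS\ge\Phi(w,\pi)-O(DmL).\tag{5}$$

*Proof.* Define
$$z^0_j=6L\max_i\pi_{ij}+mLw_j+\mathbf 1_{\{j\in T\}}+1/N.$$
For $z\ge z^0$, let $\tau_i(z)$ be the largest $\tau$ with $\sum_j\min(w_ja_{ij}/\tau,z_j)\ge1$.

Since $z_j\ge1$ on $T$ and $w\ge w^\dagger/2$, the value $\tau=q^\dagger(X_i)/2$ satisfies this inequality. Hence
$$q^\dagger(X_i)/2\le\tau_i(z)\le q_w(X_i).$$
Thus (a), (b) and (d) hold for every $z\ge z^0$, by continuity and (3).

We next check (5) at $z=z^0$. Fix $i$ and put $x_j=w_ja_{ij}/\tau_i(z^0)$. By (i) and (3), $x_j\le2n^4N$. For $\pi_{ij}>0$, the quantity $\pi_{ij}+\pi_{ij}\log(x_j/\pi_{ij})$ is at most $x_j$. It also equals
$$\pi_{ij}\big(1+\log(Nx_j)\big)+\pi_{ij}\log\frac1{N\pi_{ij}},$$
which is at most $6L\pi_{ij}+1/N\le z^0_j$. Summing over $j$ and using (b) gives $\sum_j\pi_{ij}\log(x_j/\pi_{ij})\le0$, that is,
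$$\sum_j\pi_{ij}\log\frac{w_ja_{ij}}{\pi_{ij}}\le\log\tau_i(z^0).$$
Since $D\sum_jz^0_j=\lambda\sum_j\max_i\pi_{ij}+O(DmL)$, inequality (5) holds at $z^0$.

Now choose $z\ge z^0$ to maximize $\sum_i\log\tau_i(z)-D\sum_jz_j$. A maximizer exists because each $\tau_i$ is bounded and has closed superlevel sets. Inequality (5) continues to hold.

Suppose (c) fails for some $j$, and increase $z_j$ by a small $\varepsilon>0$. Consider any $i$ with $w_ja_{ij}/\tau_i>z_j$. At $\tau=\tau_i/(1-\varepsilon)$, the defining sum is now at least
$$(1-\varepsilon)(1-z_j)+z_j+\varepsilon\ge1.$$
So $\log\tau_i$ increases by at least $\varepsilon$ for more than $D$ indices, and it decreases for none. This contradicts maximality. ∎

The next lemma is the main step. Its implied constants do not depend on $C_0$.

**Lemma 13.** *Suppose $w,z,\tau$ satisfy (a)–(d) and $D\ge L$. Then there is a mixture $\tilde q$ with $O(L^2S)$ components such that*
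$$\ell(\tilde q)\ge\sum_i\log\tau_i-DS/4,\qquad n\,h^2(\tilde q,q_w)=O(L^2S).$$

*Proof.* By (a), $S\ge mL$. Discard the components with $w_j=0$, and put
$$r_{ij}=\min(a_{ij}/\tau_i,\ z_j/w_j).$$
Let $K_1=\Theta(L^2)$ be a power of two with $K_1\ge700L^2$; its constant is fixed at the end. Let $K_0$ be the least power of two that is at least $\max(N,K_1)$.

We maintain a list of *items*. Item $c$ has a component $j(c)$ and a weight $\omega_c>0$. The list determines
$$q=\sum_c\omega_cf_{j(c)},\qquad Z_i=\sum_c\omega_cr_{i,j(c)}.$$
Initially, component $j$ is split into $\lceil K_0z_j\rceil$ items of equal weight. Then $q=q_w$, and every $Z_i=1$ by (b).

We perform one round for each $K=K_0,K_0/2,\dots,2K_1$, and each round replaces $K$ by $K/2$. There are at most $2L$ rounds, and $K<2N$ in each of them. We maintain three invariants:

- (I1) $K\omega_c\le w_{j(c)}/z_{j(c)}$ for every item.
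- (I2) There are at most $6KS$ items.
- (I3) $\sum_c\omega_c=1$, $\ \sum_iZ_i=n$, and $|Z_i-1|\le1/2$ for all $i$.

They hold initially, when there are at most $K_0S+N\le2K_0S$ items.

*Forming groups.* Put $t_c=K\omega_c$. By (I1) and (a), $t_c\le1/m$ and $t_cr_{i,j(c)}\le1$. Assign each item independently and uniformly to one of $K$ groups. For a group $G$, let
$$V_{iG}=\sum_{c\in G}t_cr_{i,j(c)}.$$
This is a sum of independent variables in $[0,1]$, with mean $Z_i\le3/2$. The same is true of $\sum_{c\in G}t_c$, whose mean is $1$.

Apply (1) with $x=2L$ to these $(n+1)K\le3nN$ sums. The total failure probability is below $1$, so we can fix a partition with
$$V_{iG}\le4L,\qquad\sum_{c\in G}t_c\le4L\qquad\text{for all }i,G.\tag{6}$$

*Changing the weights.* Apply Lemma 9 in each group, with the three functionals
$$\sum_{c\in G}\xi_c,\qquad\sum_{c\in G}\xi_c\omega_c,\qquad\sum_{c\in G}\xi_c\omega_c\sum_ir_{i,j(c)} .$$
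Given one sign $\epsilon_G\in\{\pm1\}$ per group, replace $\omega_c$ by $(1+\epsilon_G\xi_c)\omega_c$ and delete the items of weight zero.

For any choice of signs, this preserves (I1) and the two equalities in (I3). Since $\sum_{c\in G}\xi_c=0$ and fewer than $m$ coordinates are fractional, at most $|G|/2+m$ items of $G$ survive. The ratio of the number of items to $K$ therefore increases by at most $2m$ in a round. It never exceeds $2S+4mL\le6S$, which proves (I2).

Write
$$g_G=\sum_{c\in G}t_cf_{j(c)},\qquad u_G=\sum_{c\in G}\xi_ct_cf_{j(c)},\qquad U_{iG}=\sum_{c\in G}\xi_ct_cr_{i,j(c)}.$$
Lemma 9 gives $\int u_G^2/g_G\le|G|/n$. Using primes for the new values, we have
$$q'-q=\frac1K\sum_G\epsilon_Gu_G,\qquad Z_i'-Z_i=\frac1K\sum_G\epsilon_GU_{iG}.$$
Choose the signs independently and uniformly. We need three estimates.

*First estimate.* Since $q\ge g_G/K$ for every $G$,
$$\mathbb E\,h^2(q',q)\le\frac1{K^2}\sum_G\int\frac{u_G^2}q\le\frac1K\sum_G\frac{|G|}n\le\frac{6S}n.\tag{7}$$

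*Second estimate.* We have $|U_{iG}|\le V_{iG}\le4L$ and $\sum_GV_{iG}=KZ_i\le3K/2$. Hence $K^{-2}\sum_GU_{iG}^2\le6L/K$. By Hoeffding's inequality and a union bound, with probability at least $3/4$,
$$\max_i|Z_i'-Z_i|\le5L/\sqrt K.\tag{8}$$

*Third estimate.* Fix $G$. Call $i$ *exceptional* if $i\in B$, or if $w_ja_{ij}/\tau_i>z_j$ for some component $j$ occurring in $G$. By (c), at most $|B|+D|G|$ indices are exceptional. Each of them has $U_{iG}^2\le16L^2$.

For any other $i$, we have $r_{ij}=a_{ij}/\tau_i$ throughout $G$. Then $U_{iG}=u_G(X_i)/\tau_i$ and $V_{iG}=g_G(X_i)/\tau_i$, so (6) and (d) give
$$|U_{iG}|=\Big|\frac{u_G}{g_G+p}\Big|(X_i)\,\Big(V_{iG}+\frac{p(X_i)}{\tau_i}\Big)\le(4L+16)\Big|\frac{u_G}{g_G+p}\Big|(X_i).$$
By (6), Lemma 11(iii) applies to $u_G$ and $g_G$, with $s\le|G|$. Using $D\ge L$ and $|B|=O(S)$, we obtain
$$\sum_iU_{iG}^2=O\big(L^2(|G|L+|B|+D|G|)\big)=O\big(L^2(D|G|+S)\big).$$
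Summing over the $K$ groups and using (I2),
$$\mathbb E\,|Z'-Z|^2=\frac1{K^2}\sum_G\sum_iU_{iG}^2=O(L^2DS/K).\tag{9}$$

By Markov's inequality, some choice of signs satisfies (8) and also keeps the quantities in (7) and (9) within four times their bounds. Fix such a choice. The bounds (8), summed over all rounds, total at most $13L/\sqrt{K_1}\le1/2$. This maintains the last part of (I3).

*The final mixture.* After the last round, the mixture $\tilde q$ has at most $6K_1S=O(L^2S)$ components. The triangle inequality over at most $2L$ rounds gives $n\,h^2(\tilde q,q_w)=O(L^2S)$.

The square roots of the bounds (9) form a geometric series, so the final vector $Z$ satisfies
$$\sum_i(Z_i-1)^2=O(L^2DS/K_1).$$
The implied constant does not depend on $K_1$. Choose the constant in $K_1=\Theta(L^2)$ so that the right side is at most $DS/4$.

Finally, $\tilde q(X_i)\ge\tau_iZ_i$, because $r_{ij}\le a_{ij}/\tau_i$. For $x\ge1/2$ we have $\log x\ge(x-1)-(x-1)^2$. Since $\sum_iZ_i=n$,
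$$\ell(\tilde q)-\sum_i\log\tau_i\ge\sum_i\log Z_i\ge-\sum_i(Z_i-1)^2\ge-DS/4 .\qquad\blacksquare$$

*Proof of Proposition 6, part 2.* Let $(\bar w,\bar\pi)$ be any pair with finite objective, and put
$$\Delta=\big(\ell(p)-\Phi(\bar w,\bar\pi)\big)_++\lambda mL .$$
Let $(w,\pi)$ be the midpoint of $(\bar w,\bar\pi)$ and $(w^\dagger,\pi^\dagger)$. Concavity and (4) give $\Phi(w,\pi)\ge\ell(p)-O(\Delta)$. By Lemmas 12 and 13, there is a mixture $\tilde q$ with $O(L^2S)$ components and
$$\ell(\tilde q)-\ell(p)\ge\tfrac34DS-O(\Delta).$$
On the other hand, Lemma 11(ii) gives
$$\ell(\tilde q)-\ell(p)\le-\tfrac n2h^2(\tilde q,p)+O(L^3S).$$
Recall that $D=C_0L^3/6$. For $C_0$ large enough, the last term is at most $DS/4$. Therefore
$$n\,h^2(\tilde q,p)+DS=O(\Delta).$$
Lemma 13 also gives $n\,h^2(\tilde q,q_w)=O(L^2S)=O(\Delta)$. Hence $n\,h^2(q_w,p)=O(\Delta)$.

It remains to pass from the midpoint back to $q_{\bar w}$. For $x,y\ge0$,
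$$|\sqrt x-\sqrt y|\le4\,\big|\sqrt{(x+y)/2}-\sqrt y\big|.$$
Thus $h(q_{\bar w},q^\dagger)\le4h(q_w,q^\dagger)$. Together with (3), this yields $n\,h^2(q_{\bar w},p)=O(\Delta)$, as claimed. ∎

### 6.3. Proof of Theorem 8

As in [31], a large width produces a large Euclidean set spanned by few components. Here we must also keep the mixture weights nonnegative. For this we use the Khatri–Šidák inequality [13, 24]: under a centered Gaussian measure, a symmetric convex set $C$ and a symmetric slab $H$ satisfy $\Pr(C\cap H)\ge\Pr(C)\Pr(H)$.

Choose a list with $\sum_ct_c=1$ and $\sigma_{r+1}^2>1/n$, where $r=\lfloor m/2\rfloor\ge8$. There is an $r$-dimensional subspace $E$ on which
$$\sum_ct_c\xi_c=0,\qquad\|\xi\|_g^2\ge|\xi|^2/n .$$
For $\xi\in E$ with $\max_c|\xi_c|\le1/2$, the function $p_\xi=\sum_ct_c(1+\xi_c)f_{j(c)}$ belongs to $\mathcal M$ and is at most $3g/2$. Consequently,
$$\mathrm{KL}(p_\xi\|g)\le\|\xi\|_g^2,\qquad h^2(p_\xi,p_{\xi'})\ge\|\xi-\xi'\|_g^2/6 .\tag{10}$$

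Let $\xi$ be a centered Gaussian vector in $E$ that is isotropic for $\|\cdot\|_g$, with variance $1/(32n)$ in each direction. Each coordinate $\xi_c$ has variance at most $1/32$, so $\Pr[|\xi_c|>1/2]\le2e^{-4}$. Consider the set
$$A=\Big\{\xi\in E:\ \|\xi\|_g^2\le\frac r{16n},\ \ \max_c|\xi_c|\le\frac12\Big\}.$$
By Markov's inequality and $m\le3r$ applications of the Khatri–Šidák inequality,
$$\Pr(A)\ge\tfrac12(1-2e^{-4})^{3r}\ge\tfrac12e^{-0.12r}.$$

By Anderson's inequality and the Chernoff bound, any $\|\cdot\|_g$-ball of squared radius $r/(512n)$ has probability at most
$$\Pr[\chi_r^2\le r/16]\le(e^{15/16}/16)^{r/2}\le e^{-0.9r}.$$
A maximal packing of $A$ at this radius thus has at least $\frac12e^{0.78r}\ge e^{r/2}$ points.

Draw the parameter uniformly from this packing. By (10), its mutual information with the sample is at most $r/16$. Fano's inequality shows that any procedure misidentifies it with probability at least
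$$1-\frac{r/16+\log2}{r/2}\ge\frac12 .$$
By (10) again, distinct points of the packing have squared Hellinger distance $\Omega(r/n)$. Hence $R^*=\Omega(r/n)=\Omega(m/n)$. ∎

### 6.4. Proofs of Theorems 1 and 2

The upper bound in Theorem 2 is Corollary 7. If $m^*>16$, then $d_{m^*-1}^2>1/n$, and Theorem 8 gives the lower bound.

In all cases, $m^*=O(1+nR^*)$. The capped likelihood estimator therefore has risk $O(L^5(R^*+1/n))$. Let $\rho$ be the Hellinger diameter of $\mathcal M$.

*Case 1: $\rho^2\ge1/n$.* Lemma 4 gives $1/n=O(R^*)$, so the risk is $O(L^5R^*)$.

*Case 2: $\rho^2<1/n$.* The estimator lies in $\mathcal M$, so its risk is at most $\rho^2$. This is $O(R^*)$ by Lemma 4.

The running time was established in Section 4. ∎

## Appendix: Proof of Lemma 11

Expectations are taken under $p$.

**(i)** Positivity holds almost surely. Since $\mathbb E[\sum_jf_j/p]\le N$, Markov's inequality and a union bound give failure probability at most $1/n$.

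**(ii)** Round the $s$ weights of $q$ up to multiples of $1/n$, obtaining a function $v\ge q$ with $\int(v-q)\le s/n$. For each $s$ there are at most $(nN)^s=e^{sL}$ possible functions $v$. Each of them satisfies
$$\mathbb E\,e^{(\ell(v)-\ell(p))/2}=\Big(\int\sqrt{vp}\Big)^n\le\exp\Big(\frac s2-\frac n2h^2(v,p)\Big).$$
By Markov's inequality and a union bound, except with probability $\sum_{s\ge1}e^{-2sL}=O(1/n)$, all of them satisfy
$$\ell(v)-\ell(p)\le s-n\,h^2(v,p)+6sL .$$
Now use $\ell(q)\le\ell(v)$ and $h^2(v,p)\ge\frac12h^2(q,p)-s/n$.

**(iii)** Put $\phi=u/(g+p)$. Then $|\phi|\le1$. Since $(g+p)^2\ge4gp$, we also have $\mathbb E\phi^2\le\frac14\int u^2/g$.

Let $\eta=(nN)^{-3}$. Round each $\alpha_j$ toward zero and each $\gamma_j$ upward to a multiple of $\eta$, and call the resulting function $\phi'$. Then $|\phi'|\le1$ and
$$|\phi^2-\phi'^2|\le2|\phi-\phi'|\le4\eta\sum_jf_j/p .$$
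On event (i), the rounding changes each of $\sum_i\phi^2(X_i)$ and $n\,\mathbb E\phi^2$ by at most $4$.

For each $s$ there are $e^{O(sL)}$ rounded functions. Apply (1) to each $\phi'^2$, with $x$ a sufficiently large multiple of $sL$, and take a union bound. With probability $1-O(1/n)$, every $\phi$ then satisfies $\sum_i\phi^2(X_i)\le2n\,\mathbb E\phi^2+O(sL)$. This proves (iii).

**(iv)** Put $y=\sqrt{p^\circ/p}$. Then
$$\mathbb E(1-y)=\tfrac12h^2(p,p^\circ),\qquad\mathbb E(1-y)^2\le h^2(p,p^\circ),$$
and both are $O(mL/n)$ by Lemma 10. Hence $\Pr[y<1/2]=O(mL/n)$, and (1) with $x=\log n$ gives $|B|=O(mL)$.

For all $y\ge0$,
$$\min(1/y,2)\le1+(1-y)+2(1-y)^2 .$$
It follows that $\mathbb E\prod_i\min(1/y(X_i),2)\le e^{O(mL)}$. By Markov's inequality, with probability at least $1-1/n$ this product is at most $ne^{O(mL)}$. Taking logarithms gives the second assertion. ∎
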